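\documentclass{amsproc}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{P\mathcal{ML}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbf{R})}
\newcommand{\SO}{\mathrm{SO}(2)}
\newcommand{\Thu}{\mu_{\mathrm{Thu}}}

\begin{document}

\title{Simple closed geodesics in a fixed homology class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed hyperbolic surface of genus $g\geq 2$. We show that a primitive homology class of $X$ contains $L^{\delta+o(1)}$ simple closed geodesics of length at most $L$, where $\delta$ depends only on $g$ and lies strictly between $6g-7$ and $6g-6$. The same exponent governs closed geodesics of every topological type that is not null-homologous, and the result extends to surfaces with cusps. We express $\delta$ in terms of the bottom of the spectrum of the foliated Laplacian on an infinite cover of the moduli space of quadratic differentials. The exponent also gives the rate at which expanding horoballs escape to infinity on the corresponding cover of the moduli space of hyperbolic surfaces.
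\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a closed hyperbolic surface of genus $g\geq 2$. The number of closed geodesics on $X$ of length at most $L$ is asymptotic to $e^L/L$. Phillips and Sarnak \cite{PS87} and Katsuda and Sunada \cite{KS88} showed that the number of those lying in a given homology class is asymptotic to a constant times $e^L/L^{g+1}$. Prescribing the homology class thus leaves the growth rate unchanged.

Simple closed geodesics are far less numerous. Mirzakhani \cite{Mir08b} proved that those of any given topological type grow like a constant times $L^{6g-6}$; see \cite{EMM22} for an error term and \cite{Mir16,ES22} for non-simple types. The dynamical counterpart of these counts is the equidistribution of expanding horospheres on moduli space, proved by Mirzakhani \cite{Mir07} and generalized by Arana-Herrera \cite{AH19}.

It is natural to combine the two problems and count simple closed geodesics in a given homology class. The zero class contains exactly the separating curves, so it is covered by Mirzakhani's theorem. Non-zero imprimitive classes contain no simple curves. On a once-punctured torus each primitive class contains exactly one \cite{MR95}. For primitive classes on larger surfaces the horosphere method breaks down, because the moduli space that records the class has infinite volume. This counting problem was recently studied by Patsankov \cite{Pat26}, and the homology class of a typical long simple closed geodesic was studied by Arana-Herrera and Honaryar \cite{AHH}. To our knowledge, it was not known whether the count has a growth exponent, nor whether it is smaller than $L^{6g-6}$ by a power of $L$.

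We show that the exponent exists, identify it spectrally, and prove that it is never an integer. Non-integer exponents had previously appeared in counts of one-sided geodesics on non-orientable surfaces; see \cite{Mag20}.\\

\textit{Main results.} Fix integers $g\geq 1$ and $n\geq 0$ such that
\[
d:=6g-6+2n\geq 4 .
\]
Let $S$ be an oriented surface of genus $g$ with $n$ punctures and $\overline S$ be the closed surface obtained by filling them in. Denote by $\T$ the Teichm\"uller space of $S$ and by $\Mod$ the group of mapping classes that fix each puncture. The image in $H_1(\overline S;\Z)$ of a class $x\in H_1(S;\Z)$ is denoted by $\overline x$.

Let $\gamma$ be an oriented closed curve on $S$, not necessarily simple, with homology class $[\gamma]$. For $X\in\T$ and $L>0$ put
\[
s(X,\gamma,L):=\#\{\beta\in\Mod\cdot\gamma \ | \ [\beta]=[\gamma],\ \ell_\beta(X)\leq L\},
\]
where $\ell_\beta(X)$ is the length of the geodesic representative of $\beta$ on $X$.

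\begin{theorem}\label{theo:main}
There is a number $\delta=\delta_{g,n}$ with
\[
d-1<\delta<d
\]
such that, for every $X\in\T$ and every oriented closed curve $\gamma$ that is not null-homologous in $\overline S$,
\[
\lim_{L\to\infty}\frac{\log s(X,\gamma,L)}{\log L}=\delta .
\]
Moreover, there is a constant $C=C(X,\gamma)$ such that, for every $L\geq1$, no homology class contains more than $C L^\delta$ curves $\beta\in\Mod\cdot\gamma$ with $\ell_\beta(X)\leq L$.
\end{theorem}

On a closed surface, every primitive class contains a simple closed curve. All such curves are non-separating, so they lie in a single mapping class group orbit. This gives the following special case.

\begin{corollary}\label{cor:simple}
On a closed hyperbolic surface of genus $g\geq 2$, every primitive homology class contains $L^{\delta_{g,0}+o(1)}$ simple closed geodesics of length at most $L$, and $6g-7<\delta_{g,0}<6g-6$.
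\end{corollary}

To describe $\delta$, let $\Q^1$ be the space of unit area, marked, integrable holomorphic quadratic differentials on $S$, with its Masur--Veech measure. For a subgroup $\Gamma\subseteq\Mod$, the orbits of $\SL$ foliate $\SO\backslash(\Gamma\backslash\Q^1)$ by quotients of the hyperbolic plane of curvature $-1$. Let $\Delta$ be the Laplacian along these leaves and $\lambda_\Gamma\geq 0$ be the bottom of the $L^2$-spectrum of $-\Delta$.

\begin{theorem}\label{theo:spec}
Let $X$ and $\gamma$ be as in Theorem \ref{theo:main} and let $\Gamma\subseteq \Mod$ be the stabilizer of $[\gamma]$. Then $0<\lambda_\Gamma<1/4$ and
\[
\delta=d-1+\sqrt{1-4\lambda_\Gamma}.
\]
For large $L$, the count $s(X,\gamma,L)$ lies between two positive multiples of $L^\delta\, m(L)$, where $m$ is a positive non-increasing function with $m(L)=L^{-o(1)}$. The function $m$ is bounded away from zero if and only if $\lambda_\Gamma$ is an eigenvalue.
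\end{theorem}

The upper bound $\delta<d$ cannot be improved by an amount independent of the surface.

\begin{theorem}\label{theo:cusps}
For every $g\geq1$ there is a constant $C_g$ such that $d-\delta_{g,n}\leq C_g/\sqrt n$ for all $n\geq 2$.
\end{theorem}

\textit{Horoballs on the homology cover.} Let $\gamma$ be an oriented non-separating simple closed curve. Denote by $\Stab_0(\gamma)$ its stabilizer as an oriented curve and by $\Gamma\supseteq\Stab_0(\gamma)$ the stabilizer of $[\gamma]$. The horoball $\{\ell_\gamma\leq L\}/\Stab_0(\gamma)$ has finite Weil--Petersson volume, comparable to $L^d$; see \cite[Proposition 3.1]{AH19}. Let $\widehat\mu^L$ be the pushforward of its normalized volume to $\T/\Gamma$, the moduli space of hyperbolic surfaces with a marked homology class. The further pushforwards to $\T/\Mod$ equidistribute as $L\to\infty$, by \cite[Corollary 1.2]{AH19}. On $\T/\Gamma$ the mass escapes instead.

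\begin{corollary}\label{cor:horo}
For every compact set $D\subseteq\T/\Gamma$ with non-empty interior, $\widehat\mu^L(D)=L^{\delta-d+o(1)}$.
\end{corollary}

Indeed, by unfolding, the unnormalized mass of the image of a small ball $U\subseteq\T$ is comparable to $\int_U s(Y,\gamma,L)\,d\mu_{\mathrm{wp}}(Y)$. Lengths on different points of $U$ agree up to a bounded factor, so Theorem \ref{theo:main} applies.\\

\textit{Sketch of the proof of Theorems \ref{theo:main} and \ref{theo:spec}.} Fix $X\in\T$ and let $\ML$ be the space of measured laminations on $S$. For $\phi\in\Mod$ and a subgroup $\Gamma\subseteq\Mod$ define
\begin{gather*}
\|\phi\|:=\sup_{\xi\in\ML\setminus\{0\}}\frac{\ell_{\phi\xi}(X)}{\ell_\xi(X)},\qquad
M_\Gamma(L):=\#\{\phi\in\Gamma\ |\ \|\phi\|\leq L\},\\
\delta_\Gamma:=\limsup_{L\to\infty}\frac{\log M_\Gamma(L)}{\log L}.
\end{gather*}
We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The argument has four steps. The first replaces curves by mapping classes.

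\begin{proposition}\label{prop:curves}
Let $\gamma$ be as in Theorem \ref{theo:main} and $\Gamma$ be the stabilizer of $[\gamma]$.
\begin{enumerate}
\item Every $\beta\in\Mod\cdot\gamma$ equals $\phi\gamma$ for some $\phi\in \Mod$ with $\|\phi\|\lesssim\ell_\beta(X)$.
\item For every $A\geq1$ there is a constant $C$ such that, for all $L\geq 1$,
\[
\#\{\phi\in\Gamma\ |\ L/A\leq\|\phi\|\leq L\}\leq C\cdot s(X,\gamma,CL).
\]
\end{enumerate}
\end{proposition}

The second step is modelled on the Elstrodt--Patterson--Sullivan formula for Kleinian groups \cite{Sul87}. It rests on the link between orbit counting in Teichm\"uller space and mixing, developed in \cite{ABEM12}.

\begin{proposition}\label{prop:eps}
Let $\Gamma\subseteq\Mod$ be any subgroup. If $\lambda_\Gamma\geq1/4$, then $\delta_\Gamma\leq d-1$. If $\lambda_\Gamma<1/4$, then $\delta_\Gamma=d-1+\sqrt{1-4\lambda_\Gamma}$ and the following hold.
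\begin{enumerate}
\item For $L\geq 1$ we have $M_\Gamma(L)\asymp L^{\delta_\Gamma}m(L)$, where $m$ is positive and non-increasing, $m(L)=L^{-o(1)}$, and $m(AL)\geq m(L)/A$ for all $A\geq 1$. Moreover, $\inf m>0$ if and only if $\lambda_\Gamma$ is an eigenvalue.
\item There is a constant $C$ such that, for $L\geq1$, every coset $\psi\Gamma$ contains at most $CL^{\delta_\Gamma}$ elements of norm at most $L$.
\end{enumerate}
\end{proposition}

The last two steps concern the stabilizer $\Gamma$ of a class $x\in H_1(S;\Z)$ with $\overline x\neq0$.

\begin{proposition}\label{prop:lower}
For such a stabilizer, $\delta_\Gamma>d-1$.
\end{proposition}

\begin{proposition}\label{prop:upper}
For such a stabilizer, $\lambda_\Gamma>0$.
\end{proposition}

Proposition \ref{prop:lower} uses Beardon's argument for Fuchsian groups with cusps \cite{Bea68}, in the form given in \cite{DOP00}; see \cite{Yan19} for related arguments for groups with contracting elements. The stabilizer of a simple closed curve plays the role of the parabolic subgroup. Proposition \ref{prop:upper} is in the spirit of Brooks's theorem on non-amenable covers \cite{Bro85}. We deduce it from Forni's variational formulas for the Hodge norm \cite{For02} and the spectral gap of Avila and Resende \cite{AR12}.

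\begin{proof}[Proof of Theorems \ref{theo:main} and \ref{theo:spec}]
Let $\Gamma$ be the stabilizer of $[\gamma]$. Propositions \ref{prop:eps}, \ref{prop:lower}, and \ref{prop:upper} give $0<\lambda_\Gamma<1/4$, so
\[
\delta:=\delta_\Gamma=d-1+\sqrt{1-4\lambda_\Gamma}
\]
lies in $(d-1,d)$. The groups $\Gamma$ arising from different curves are conjugate, by Lemma \ref{lem:stab} below. Hence $\delta$ depends only on $g$ and $n$.

If $\beta\in\Mod\cdot\gamma$ lies in the class $\psi[\gamma]$, then the mapping class given by Proposition \ref{prop:curves}(1) lies in $\psi\Gamma$. Proposition \ref{prop:eps}(2) therefore gives the bound that is uniform in the homology class. Taking $\psi=1$ also gives
\[
s(X,\gamma,L)\leq M_\Gamma(CL)\lesssim L^\delta m(L).
\]

For the lower bound, note that $M_\Gamma(L/A)\lesssim A^{1-\delta}M_\Gamma(L)$ for $L\geq A\geq 1$, and that $\delta>1$. Fix $A$ so large that $M_\Gamma(L/A)\leq M_\Gamma(L)/2$ for $L\geq A$. Proposition \ref{prop:curves}(2) then gives $s(X,\gamma,CL)\gtrsim L^\delta m(L)$ for $L\geq A$. As $m$ is non-increasing, $s(X,\gamma,L)\asymp L^\delta m(L)$ for large $L$. The remaining claims are properties of $m$ listed in Proposition \ref{prop:eps}(1).
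\end{proof}

\textit{The leading constant.} Theorem \ref{theo:spec} falls short of an asymptotic formula with a leading constant. We do not decide whether the factor $m(L)$ is needed.

\begin{question}
Is $\lambda_\Gamma$ an eigenvalue when $S$ is closed? Does $\delta_{g,0}-(6g-7)$ tend to zero as $g\to\infty$?
\end{question}

\textit{Organization of the paper.} Notation and quoted results are collected in \S2. Propositions \ref{prop:curves} and \ref{prop:eps} are proved in \S3. Propositions \ref{prop:lower} and \ref{prop:upper} and Theorem \ref{theo:cusps} are proved in \S4.

\section{Background material}

\textit{Lengths and intersection numbers.} The surface $X\in\T$ is fixed from now on. We write $|\beta|:=\ell_\beta(X)$ for curves and laminations. For finite collections of curves, lengths and intersection numbers are summed over the components.

The projectivization $\PML$ of $\ML$ is compact, and length and the intersection number $i(\cdot,\cdot)$ are continuous and homogeneous on $\ML$. The Thurston measure $\Thu$ on $\ML$ is $\Mod$-invariant and satisfies $\Thu(tE)=t^d\Thu(E)$.

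The number $\log\|\phi\|\geq0$ is an asymmetric Thurston distance between points of the orbit of $X$. The norm is submultiplicative, and only finitely many $\phi$ have norm below a given bound. The inequality $|\phi\beta|\leq\|\phi\|\,|\beta|$ holds for all closed curves $\beta$ \cite{Thu98}.

Fix a finite collection $c$ of simple closed curves that fills $S$. By compactness, $|\xi|\asymp i(c,\xi)$ and $i(\xi,\eta)\lesssim|\xi||\eta|$ on $\ML$. Thus $|\phi\xi|\asymp i(\phi^{-1}c,\xi)\lesssim|\phi^{-1}c||\xi|$, while $|\phi^{-1}c|\asymp i(c,\phi c)\asymp|\phi c|\lesssim\|\phi\|$. It follows that
\begin{equation}\label{eq:norm}
\|\phi\|\asymp|\phi c|\asymp i(c,\phi c)\asymp|\phi^{-1}c|\asymp\|\phi^{-1}\|.
\end{equation}

Two laminations $\xi,\eta\in\ML$ \textit{fill} if $i(\xi,\zeta)+i(\eta,\zeta)>0$ for all $\zeta\in\ML\setminus\{0\}$. This is an open condition. For $(\xi,\eta)$ in a compact set of filling pairs,
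\begin{equation}\label{eq:fill}
|\zeta|\asymp i(\xi,\zeta)+i(\eta,\zeta)\qquad\text{for all }\zeta\in\ML.
\end{equation}
Almost every $\xi$ is minimal, meets every essential curve, and has positive intersection with a given $\eta\neq 0$. Hence almost every $\xi$ fills with $\eta$.

A pseudo-Anosov mapping class $p$ has two fixed points $[\xi^+],[\xi^-]\in\PML$. Each of them fills with every other point of $\PML$. As $j\to\infty$, the maps $p^{\pm j}$ converge to $[\xi^\pm]$ uniformly on compact subsets of $\PML\setminus\{[\xi^\mp]\}$; see \cite{Iva92}.\\

\textit{Quadratic differentials.} Let $\Q$ be the space of non-zero, marked, integrable holomorphic quadratic differentials on $S$, of any area. By Gardiner and Masur \cite{GM91}, recording the vertical and horizontal foliations identifies $\Q$ with the set of filling pairs $(\xi,\eta)\in\ML\times\ML$. The area of $(\xi,\eta)$ is $i(\xi,\eta)$.

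The action of $\Mod$ on $\Q$ is properly discontinuous and commutes with the action of $\SL$. The diagonal subgroup acts by
\[
a_t(\xi,\eta)=(e^t\xi,e^{-t}\eta).
\]
The measure $\mu:=\Thu\times\Thu$ is a multiple of the Masur--Veech measure; see \cite{Mas82,Mir08a}. In particular it is $\SL$-invariant and gives finite volume to $\Mod\backslash\Q^1$.

We have $\Q\cong\Q^1\times\R_{>0}$, and $\SL$ acts trivially on the second factor. So the representation on $L^2(\Gamma\backslash\Q)$ is a multiple of the one on $L^2(\Gamma\backslash\Q^1)$, and either may be used to compute $\lambda_\Gamma$.\\

\textit{The foliated Laplacian.} On $\SO$-invariant vectors of a unitary representation of $\SL$, the Casimir operator defines the non-negative self-adjoint operator $-\Delta$; see \cite[\S3]{AG13}. The element $a_t$ moves points a distance $2t$ along the leaves. If $f,h$ are $\SO$-invariant with spectral measure $\sigma_{f,h}$, then
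\begin{equation}\label{eq:spherical}
\langle f\circ a_t,h\rangle=\int\Phi_\lambda(t)\,d\sigma_{f,h}(\lambda),
\end{equation}
where, for $\lambda=z(1-z)$,
\[
\Phi_\lambda(t):=\frac1{2\pi}\int_0^{2\pi}(\cosh 2t+\sinh 2t\cos\theta)^{-z}\,d\theta .
\]
Put $\kappa(\lambda):=1-\sqrt{1-4\lambda}$ for $0\leq\lambda\leq1/4$. The integral formula gives, for $t\geq 0$,
\begin{equation}\label{eq:decay}
\begin{split}
&\Phi_\lambda(t)\asymp e^{-\kappa(\lambda)t}\quad\text{uniformly for $\lambda$ in compact subsets of }[0,1/4),\\
&|\Phi_{\lambda'}(t)|\leq\Phi_\lambda(t)\quad\text{whenever }0\leq\lambda\leq\min\{\lambda',1/4\}.
\end{split}
\end{equation}
Also $\Phi_\lambda(t)=1-\lambda t^2+O(t^4)$ as $t\to0$.

Let $Y$ be the quotient of $\Q^1$ by the group of all mapping classes, including those that permute punctures, with its Masur--Veech probability measure. Up to a null set, $Y$ is the principal stratum.

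\begin{theorem}[\cite{AR12}; see also \cite{AG13}]\label{theo:gap}
On the $\SO$-invariant functions of mean zero in $L^2(Y)$, the spectrum of $-\Delta$ is bounded away from $0$.
\end{theorem}

\textit{Stabilizers of homology classes.}

\begin{lemma}\label{lem:stab}
Let $x\in H_1(S;\Z)$ satisfy $\overline x\neq0$ and let $\Gamma$ be its stabilizer. Then $\Gamma$ is the stabilizer of $[\alpha]$ for some oriented non-separating simple closed curve $\alpha$. In particular, $\Gamma\supseteq\Stab_0(\alpha)$, and all such groups $\Gamma$ are conjugate. Moreover, $\Gamma$ contains a pseudo-Anosov element.
\end{lemma}

\begin{proof}
The class $\overline x$ is a positive multiple of a primitive class, so $\overline x=k\overline{[\alpha]}$ for some $k\geq1$ and some oriented non-separating simple closed curve $\alpha$. The difference $x-k[\alpha]$ is a combination of loops around punctures and is fixed by $\Mod$. Hence $x$ and $[\alpha]$ have the same stabilizer. The conjugacy follows because $\Mod$ is transitive on oriented non-separating curves.

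Since $d\geq4$, the surface $S$ contains an essential separating curve. Applying a high power of a pseudo-Anosov map to it gives two separating curves $\beta,\beta'$ that fill. The Dehn twists $T_\beta$ and $T_{\beta'}$ act trivially on $H_1(S;\Z)$, and $T_\beta T_{\beta'}^{-1}$ is pseudo-Anosov by Thurston's construction \cite[\S14.1]{FM12}.
\end{proof}

\section{Counting mapping classes and curves}

\textit{Setting.} In this section we prove Propositions \ref{prop:eps} and \ref{prop:curves}. Implied constants may depend on $X$ and on any curve, subgroup, or compact set that has been fixed. They never depend on $\phi$, $\psi$, $t$, or $L$. Let $B:=\{\xi\in\ML\ |\ |\xi|\leq1\}$. Proportions of $B$ are measured with $\Thu$.\\

\textit{Orbit segments joining two compact sets.} We first estimate the measure of the set of Teichm\"uller geodesics that run from a compact set to one of its translates. The lower bound holds for every mapping class, with no assumption on the time spent in the thin part.

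\begin{lemma}\label{lem:generic}
Let $D\subseteq\ML\setminus\{0\}$ be compact. There is a compact set $K\subseteq\Q$ such that, for every $\zeta\in D$, at least nine tenths of the points $\xi\in B$ satisfy $(\xi,\zeta)\in K$ and $(\zeta,\xi)\in K$.
\end{lemma}

\begin{proof}
Given $\zeta\in D$, almost every $\xi$ fills with $\zeta$. Choose a compact set $E\subseteq B$ of such points that makes up at least nine tenths of $B$. As filling is an open condition, $\zeta$ has a compact neighborhood $V$ with $E\times V\subseteq\Q$. Cover $D$ by finitely many such neighborhoods, and let $K$ be the union of the corresponding sets $E\times V$ and $V\times E$.
\end{proof}

\begin{lemma}\label{lem:boxes}
The following hold for $t\geq0$ and $\phi\in\Mod$.
\begin{enumerate}
\item If $K\subseteq\Q$ is compact, then $\mu(K\cap a_{-t}\phi K)\lesssim e^{-dt}$, and this intersection is empty unless $\|\phi\|\lesssim e^t$.
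\item There is a compact set $K_0\subseteq\Q$ such that $\mu(K_0\cap a_{-t}\phi K_0)\gtrsim e^{-dt}$ whenever $e^t\leq\|\phi\|\leq2e^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K_1,K_2\subseteq\ML$ be the two projections of $K$. A point $(\xi,\eta)$ of the intersection satisfies
\[
(\xi,\eta)\in K,\qquad (e^t\phi^{-1}\xi,\ e^{-t}\phi^{-1}\eta)\in K .
\]
So the intersection lies in $(e^{-t}\phi K_1)\times K_2$, which has measure $e^{-dt}\Thu(K_1)\Thu(K_2)$. If such a point exists, then \eqref{eq:fill} applied to the second pair gives, for every $\zeta\in\ML$,
\[
|\phi^{-1}\zeta|\asymp e^t\,i(\xi,\zeta)+e^{-t}\,i(\eta,\zeta)\lesssim e^t|\zeta| .
\]
By \eqref{eq:norm}, $\|\phi\|\lesssim e^t$.

(2) Apply Lemma \ref{lem:generic} to the unit sphere of $\ML$. The intersection number has a positive lower bound on compact subsets of $\Q$. So there is $c_0>0$ such that, for each $\zeta$ with $|\zeta|=1$, nine tenths of the points $\xi\in B$ satisfy $i(\xi,\zeta)\geq c_0$.

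Take $\zeta$ to be the longest component of $\phi^{-1}c$, scaled to length one. By \eqref{eq:norm},
\[
\|\phi\|\geq|\phi\xi|\asymp i(\phi^{-1}c,\xi)\gtrsim\|\phi\|\cdot i(\zeta,\xi)\qquad\text{for }\xi\in B.
\]
The same reasoning applies to $\phi^{-1}$. Since $\|\phi\|\asymp\|\phi^{-1}\|\asymp e^t$, there is a fixed compact set $D\subseteq\ML\setminus\{0\}$ with the following property: $e^{-t}\phi\xi\in D$ for nine tenths of $\xi\in B$, and $e^{-t}\phi^{-1}\eta\in D$ for nine tenths of $\eta\in B$.

Let $K_0$ be the set given by Lemma \ref{lem:generic} for $D$. By Fubini's theorem, at least six tenths of the pairs $(\xi,\eta)\in B\times B$ satisfy both
\[
q:=(e^{-t}\phi\xi,\ \eta)\in K_0\qquad\text{and}\qquad \phi^{-1}a_tq=(\xi,\ e^{-t}\phi^{-1}\eta)\in K_0 .
\]
The map $(\xi,\eta)\mapsto q$ multiplies $\mu$ by $e^{-dt}$, which proves the claim.
\end{proof}

\textit{The spectral formula.}

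\begin{proof}[Proof of Proposition \ref{prop:eps}]
Let $K\supseteq K_0$ be compact and $\SO$-invariant. Put
\[
f_K:=\sum_{\phi\in\Gamma}\mathbf 1_{\phi K}\in L^2(\Gamma\backslash\Q),\qquad c_K(t):=\langle f_K\circ a_t,f_K\rangle .
\]
By unfolding, $c_K(t)$ is a constant multiple of $\sum_{\phi\in\Gamma}\mu(K\cap a_{-t}\phi K)$. Lemma \ref{lem:boxes} gives a constant $C$ such that
\begin{equation}\label{eq:sandwich}
\#\{\phi\in\Gamma\ |\ e^t\leq\|\phi\|\leq2e^t\}\lesssim e^{dt}c_K(t)\lesssim M_\Gamma(Ce^t).
\end{equation}
Let $\sigma_K$ be the spectral measure of $f_K$ and $\lambda_K\geq\lambda_\Gamma$ be the bottom of its support.

Suppose that $\lambda_K\geq1/4$. By \eqref{eq:spherical} and \eqref{eq:decay}, $c_K(t)\lesssim e^{-(1-\epsilon)t}$ for every $\epsilon>0$. Summing \eqref{eq:sandwich} over dyadic ranges gives $\delta_\Gamma\leq d-1$. This settles the case $\lambda_\Gamma\geq1/4$.

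Suppose that $\lambda_K<1/4$. Fix $\lambda'\in(\lambda_K,1/4)$ and define
\[
m(L):=\int_{[\lambda_K,\lambda']}L^{\kappa(\lambda_K)-\kappa(\lambda)}\,d\sigma_K(\lambda).
\]
This function is positive and non-increasing. It satisfies $m(AL)\geq m(L)/A$ because $0\leq\kappa\leq 1$. It is $L^{-o(1)}$ because $\lambda_K$ lies in the support of $\sigma_K$. The spectrum above $\lambda'$ contributes $O(e^{-\kappa(\lambda')t})$ to $c_K(t)$, so for large $t$
\[
c_K(t)\asymp e^{-\kappa(\lambda_K)t}\,m(e^t).
\]
Put $\delta:=d-\kappa(\lambda_K)>d-1$. The second inequality in \eqref{eq:sandwich} gives $M_\Gamma(L)\gtrsim L^\delta m(L)$. The first, summed over dyadic ranges, gives
\[
M_\Gamma(L)\lesssim L^\delta m(L)\sum_{j\geq0}2^{-j(\delta-1)}\lesssim L^\delta m(L).
\]
Hence $\delta_\Gamma=d-\kappa(\lambda_K)$. Together with the previous paragraph, this shows that $\min\{\lambda_K,1/4\}$ does not depend on $K$.

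Now assume that $\lambda_\Gamma<1/4$. We claim that $\lambda_K=\lambda_\Gamma$. Let $0<\epsilon<1/4-\lambda_\Gamma$. By density there is a real, bounded, compactly supported, $\SO$-invariant function $h$ whose spectral measure gives positive mass to $[\lambda_\Gamma,\lambda_\Gamma+\epsilon]$. By \eqref{eq:spherical} and \eqref{eq:decay},
\[
\langle h\circ a_t,h\rangle\gtrsim e^{-\kappa(\lambda_\Gamma+\epsilon)t}\qquad\text{for large }t.
\]
For a large enough compact set $K'$ we have $|h|\lesssim f_{K'}$, so $c_{K'}(t)$ obeys the same lower bound. Therefore $\lambda_K=\lambda_{K'}\leq\lambda_\Gamma+\epsilon$, and the claim follows. Thus $\delta_\Gamma=d-1+\sqrt{1-4\lambda_\Gamma}$.

If $\lambda_\Gamma$ is an eigenvalue, the same argument works with $\epsilon=0$. Then \eqref{eq:sandwich} gives $M_\Gamma(L)\gtrsim L^{\delta_\Gamma}$, so $\inf m>0$. If it is not an eigenvalue, then $m(L)\to\sigma_K(\{\lambda_\Gamma\})=0$. This proves (1).

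For (2), let $f_\psi:=\sum_{\phi\in\Gamma}\mathbf 1_{\phi\psi^{-1}K}$. Its norm is bounded independently of $\psi$, since
\[
\|f_\psi\|_2^2\lesssim\sum_{\phi\in\Mod}\mu(K\cap\phi K)<\infty .
\]
Unfolding as before and using Lemma \ref{lem:boxes}(2),
\[
\#\{\phi\in\psi\Gamma\ |\ e^t\leq\|\phi\|\leq2e^t\}\lesssim e^{dt}\langle f_K\circ a_t,f_\psi\rangle\lesssim e^{dt}\Phi_{\lambda_\Gamma}(t)\lesssim e^{\delta_\Gamma t}.
\]
Summing over dyadic ranges completes the proof.
\end{proof}

\textit{From curves to mapping classes.} The next lemma contains Proposition \ref{prop:curves}(1). We will also apply it to pairs of curves.

\begin{lemma}\label{lem:short}
Let $\gamma$ be a finite ordered collection of oriented, non-trivial, non-peripheral closed curves. Every $\beta\in\Mod\cdot\gamma$ equals $\phi\gamma$ for some $\phi\in \Mod$ with $\|\phi\|\lesssim|\beta|$.
\end{lemma}

\begin{proof}
Realize $\beta$ and $c$ by geodesics on $X$. Their union is a connected graph of length $\lesssim|\beta|$ whose complementary regions are disks or once-punctured disks. Apply the following two moves for as long as possible:
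\begin{itemize}
\item delete an edge that is not on $\beta$ and that separates two different regions, at least one of them unpunctured;
\item delete an edge that ends at a vertex of valence one.
\end{itemize}
The resulting graph $G$ contains $\beta$, and its complementary regions are still disks or once-punctured disks. Each component of $S\setminus\beta$ now contains either a single region or only punctured regions.

The number of crossings of $\beta$ and the number of components of $S\setminus\beta$ are bounded in terms of $\gamma$. So the number of regions is bounded. After forgetting vertices of valence two, the Euler characteristic bounds the number of edges of $G$. Record $\beta$ as a collection of edge loops in $G$; their combinatorial lengths are bounded as well. Hence, up to the action of $\Mod$, there are only finitely many possibilities for the pair $(G,\beta)$.

For each possibility fix a model $(G_j,\gamma)$, and homotope the components of $c$ to edge loops in $G_j$. Let $\phi$ carry the relevant model to $(G,\beta)$. Then $\phi\gamma=\beta$, and $\phi c$ is represented by edge loops in $G$ with boundedly many edges. So $|\phi c|\lesssim|\beta|$, and \eqref{eq:norm} gives the result.
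\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curves}(2)]
Choose an essential simple closed curve $\gamma'$ such that $i(\gamma,\xi)=0$ implies $i(\gamma',\xi)=0$ for $\xi\in\ML$. If $\gamma$ fills $S$, any curve will do. Otherwise take a non-peripheral boundary component of the subsurface filled by $\gamma$.

Let $p\in\Gamma$ be pseudo-Anosov, with fixed points $[\xi^\pm]$. Every point of $\PML$ fills with $\xi^+$ or with $\xi^-$. So we can write $\PML=D^+\cup D^-$, where $D^\pm$ is compact and all its points fill with $\xi^\pm$. For a large fixed $j$, all points of $D^\pm$ also fill with $p^{\pm j}\gamma'$. Put $\gamma_\pm:=p^{\pm j}\gamma\in\Gamma\cdot\gamma$. By the choice of $\gamma'$ and compactness, whenever $[\zeta]\in D^\pm$ and $|\zeta|\asymp1$ we have
\begin{equation}\label{eq:two}
|\xi|\asymp i(\gamma_\pm,\xi)+i(\zeta,\xi)\qquad\text{for all }\xi\in\ML .
\end{equation}

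Let $\phi\in\Gamma$ satisfy $L/A\leq\|\phi\|\leq L$. By \eqref{eq:norm}, some component $c_k$ of $c$ has $|\phi^{-1}c_k|\asymp L$. Put $\zeta:=\phi^{-1}c_k/L$, choose the sign so that $[\zeta]\in D^\pm$, and put $\beta:=\phi\gamma_\pm$. Then $\beta\in\Mod\cdot\gamma$, $[\beta]=[\gamma]$, and $|\beta|\lesssim L$.

It remains to see that the map $\phi\mapsto(\beta,k)$ has fibers of bounded size. By \eqref{eq:two},
\[
|\phi^{-1}\xi|\asymp i(\beta,\xi)+i(c_k,\xi)/L\qquad\text{for all }\xi\in\ML.
\]
The right side depends only on $(\beta,k)$. If $\phi$ and $\psi$ have the same image, then $|\phi^{-1}\xi|\asymp|\psi^{-1}\xi|$ for all $\xi$, so $\|\phi^{-1}\psi\|\lesssim1$. This leaves boundedly many choices for $\psi$.
\end{proof}

\section{Bounds on the exponent}

\textit{Setting.} Fix an oriented non-separating simple closed curve $\alpha$. Put $x:=[\alpha]$ and let $\Gamma$ be the stabilizer of $x$. By Lemma \ref{lem:stab}, it is enough to prove Propositions \ref{prop:lower} and \ref{prop:upper} for this group.\\

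\textit{The lower bound.} The stabilizer of $\alpha$ already grows with exponent at least $d-1$.

\begin{lemma}\label{lem:cusp}
The series $\sum_{h\in\Stab_0(\alpha)}\|h\|^{-(d-1)}$ diverges.
\end{lemma}

\begin{proof}
The space of measured laminations of $S\setminus\alpha$ has dimension $d-2\geq2$, and $\Stab_0(\alpha)$ surjects onto the pure mapping class group of $S\setminus\alpha$. Fix an oriented essential simple closed curve $\beta_0$ in $S\setminus\alpha$. On laminations of $S\setminus\alpha$, the length $|\cdot|$ is comparable to the length in any finite area hyperbolic metric on $S\setminus\alpha$. So, by \cite[Theorem 1.1]{Mir08b}, for large $L$ there are $\gtrsim L^{d-2}$ curves $\beta\in\Stab_0(\alpha)\cdot\beta_0$ with $|\beta|\leq L$.

Apply Lemma \ref{lem:short} to the pair $(\alpha,\beta_0)$. For each such $\beta$ it gives $h_\beta\in\Stab_0(\alpha)$ with $h_\beta\beta_0=\beta$ and $\|h_\beta\|\lesssim L$. The elements $T_\alpha^kh_\beta$ with $0\leq k\leq L$ are pairwise distinct. By \cite[Proposition 3.4]{FM12},
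\[
i(c,T_\alpha^kh_\beta c)\leq i(c,h_\beta c)+k\cdot i(\alpha,c)^2\lesssim L .
\]
By \eqref{eq:norm}, the group $\Stab_0(\alpha)$ has $\gtrsim L^{d-1}$ elements of norm $\lesssim L$ for every large $L$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $W\subseteq\PML$ be the open set of classes that fill with $\alpha$. The map $[\xi]\mapsto(\xi/i(\xi,\alpha),\alpha)$ embeds $W$ in $\Q$ and is $\Stab_0(\alpha)$-equivariant. Hence $\Stab_0(\alpha)$ acts properly discontinuously on $W$.

Let $p\in\Gamma$ be pseudo-Anosov. Its fixed points $[\xi^\pm]$ lie in $W$. The stabilizer $F$ of $[\xi^+]$ in $\Stab_0(\alpha)$ is finite. Choose compact neighborhoods $U^\pm\subseteq W$ of $[\xi^\pm]$ such that $hU^+\cap U^+=\emptyset$ for all $h\in\Stab_0(\alpha)\setminus F$.

Pick one element $h$ from each left coset of $F$, and discard the finitely many for which $hU^+$ meets $U^-$. Call the remaining set $H$. The sets $hU^+$, $h\in H$, are pairwise disjoint, and their union $V$ misses $U^-$. Norms within a coset of $F$ are comparable, so Lemma \ref{lem:cusp} gives
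\begin{equation}\label{eq:div}
\sum_{h\in H}\|h\|^{-(d-1)}=\infty .
\end{equation}

For a large fixed $j$ we have $p^jV\subseteq U^+$. The elements $hp^j\in\Gamma$, $h\in H$, then map $V$ into the pairwise disjoint proper subsets $hU^+$ of $V$. They therefore generate a free semigroup. By submultiplicativity of the norm, for every $r>0$,
\[
\sum_{\phi\in\Gamma}\|\phi\|^{-r}\geq\sum_{k\geq1}\Big(\|p^j\|^{-r}\sum_{h\in H}\|h\|^{-r}\Big)^k .
\]
By \eqref{eq:div} and monotone convergence, the expression in parentheses is at least $1$ for some $r>d-1$. For this $r$ the left side diverges, so $\delta_\Gamma\geq r>d-1$.
\end{proof}

\textit{Variation of the Hodge norm.} For $q\in\Q$ and $\tau$ in the upper half-plane, let $q_\tau$ be obtained by replacing the flat coordinates $z$ of $q$ by $\mathrm{Re}\,z+\tau\,\mathrm{Im}\,z$. Up to scaling and rotation, this parametrizes the leaf through $q$ isometrically. The period matrix $\Omega(\tau)$ of the closed Riemann surface underlying $q_\tau$ is a holomorphic map to the Siegel upper half-space.

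Move $\Omega(i)$ to $iI$ by an element of $\mathrm{Sp}(2g,\R)$, and let $\mathsf B(q)$ be the derivative at $\tau=i$ of the resulting map. This symmetric matrix is defined up to $\mathsf B\mapsto U\mathsf BU^{T}$ with $U$ unitary. Its operator norm is at most $1$ by the Schwarz lemma. Let $b(q)\in[0,1]$ be the square of its smallest singular value. The function $b$ is continuous and $\SO$-invariant, and it descends to $Y$.

For $y\in H_1(\overline S;\R)\setminus\{0\}$, let $u_y\colon\Q\to\R$ be the logarithm of the squared Hodge norm of $y$. The next lemma is essentially contained in \cite{For02,Tre13}; we include the short proof.

\begin{lemma}\label{lem:hodge}
For every $y\neq0$ we have $|\nabla u_y|\leq\|\mathsf B\|\leq 1$ and $\Delta u_y\geq b$, where derivatives are taken along the leaves. Moreover, $\int_Yb>0$.
\end{lemma}

\begin{proof}
The group $\mathrm{Sp}(2g,\R)$ is transitive on pairs consisting of a point of Siegel space and a vector of Hodge norm one at that point. We may therefore assume that $\Omega(i)=iI$ and that the squared norm of $y$ is
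\[
N(\tau)=v^T(\mathrm{Im}\,\Omega(\tau))^{-1}v
\]
for a unit vector $v\in\R^g$. The matrix $\mathrm{Im}\,\Omega$ is harmonic, and $\partial\,\mathrm{Im}\,\Omega=\mathsf B/2i$ at $\tau=i$. At that point, therefore,
\[
N=1,\qquad\partial N=-\frac{v^T\mathsf Bv}{2i},\qquad\partial\overline\partial N=\frac{|\mathsf Bv|^2}{2}.
\]
Since $\Delta=4\partial\overline\partial$ at $\tau=i$, we get
\[
|\nabla u_y|=|v^T\mathsf Bv|\leq\|\mathsf B\|,\qquad\Delta u_y=2|\mathsf Bv|^2-|v^T\mathsf Bv|^2\geq|\mathsf Bv|^2\geq b .
\]

As $b$ is continuous, the last claim follows once we find a point where $\mathsf B$ is invertible. Let $\alpha_1,\dots,\alpha_g$ be disjoint simple closed curves that form the first half of a symplectic basis of $H_1(\overline S;\Z)$, and compute $\Omega$ in this basis. Let $q$ have horizontal foliation $\alpha_1+\dots+\alpha_g$. It consists of horizontal cylinders, of moduli $m_1,\dots,m_g>0$. On $q_\tau$ these cylinders have moduli $m_j\,\mathrm{Im}\,\tau$.

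For $v\in\R^g$, the holomorphic one-form with periods $v_j$ on $\alpha_j$ has area $v^T\mathrm{Im}\,\Omega(\tau)\,v$. By the Cauchy--Schwarz inequality on each cylinder,
\[
v^T\mathrm{Im}\,\Omega(\tau)\,v\geq\mathrm{Im}\,\tau\cdot\sum_jm_jv_j^2 .
\]
For $v\neq 0$, the function $v^T\Omega(\tau)v$ is thus a self-map of the upper half-plane with positive angular derivative at infinity. By the Julia--Carath\'eodory theorem, $v^T\Omega'(ir)v$ converges to this angular derivative as $r\to+\infty$. Hence $\Omega'(ir)$ converges to a real positive definite matrix, and $\mathsf B(q_{ir})$ is invertible for large $r$.
\end{proof}

\textit{The upper bound.} On average, the Hodge norm of $\overline x$ increases as one moves along a leaf. We show that this is incompatible with almost invariant vectors.

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Put $Z:=\Gamma\backslash\Q^1$, with the measure pulled back from $Y$, and put $a:=a_{1/2}$. Suppose that $\lambda_\Gamma=0$. Then there are $\SO$-invariant unit vectors $f_j\in L^2(Z)$ with $\|f_j\circ a-f_j\|_2\to0$. Replacing $f_j$ by $|f_j|$, we may assume that $f_j\geq0$.

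The function $u:=u_{\overline x}$ descends to $Z$, and $|u\circ a-u|\leq1$ by Lemma \ref{lem:hodge}. Consider
\[
I_j:=\int_Z(u\circ a-u)\,f_j^2 .
\]
The functions $u$ and $f_j$ are $\SO$-invariant, and $a$ is conjugate to $a^{-1}$ by a rotation. So
\[
I_j=\int_Z(u\circ a^{-1}-u)\,f_j^2=-\int_Z(u\circ a-u)\,(f_j\circ a)^2 .
\]
Averaging the two expressions for $I_j$ and using the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:small}
I_j=\frac12\int_Z(u\circ a-u)\big(f_j^2-(f_j\circ a)^2\big)\leq\|f_j-f_j\circ a\|_2\longrightarrow0 .
\end{equation}

We now bound $I_j$ from below. By rotation invariance, we may replace $u\circ a$ in the definition of $I_j$ by the mean of $u$ over the leafwise circle of radius $1$. By Green's formula, this mean minus $u$ equals $G*\Delta u$, where $G\geq0$ is a non-zero integrable radial kernel supported in the unit disk. By Lemma \ref{lem:hodge}, $G*\Delta u\geq G*b$. The function $G*b$ is bounded and defined on $Y$. Hence
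\[
I_j\geq\int_Y(G*b)\,F_j^2,\qquad\text{where}\quad F_j(q):=\Big(\sum_{z\in Z\text{ over }q}f_j(z)^2\Big)^{1/2}.
\]

Each $F_j$ is a non-negative $\SO$-invariant unit vector in $L^2(Y)$. The triangle inequality in each fiber gives
\[
\|F_j\circ a-F_j\|_2\leq\|f_j\circ a-f_j\|_2\longrightarrow 0.
\]
By Theorem \ref{theo:gap}, $F_j\to1$ in $L^2(Y)$. Therefore
\[
\liminf_{j\to\infty}I_j\geq\int_YG*b=\|G\|_1\int_Yb>0 ,
\]
which contradicts \eqref{eq:small}.
\end{proof}

\textit{Surfaces with many cusps.} Let $L^+_{g,n}$ be the sum of the non-negative Lyapunov exponents of the Hodge bundle $H^1(\overline S;\R)$ over the principal stratum. The Kontsevich--Forni formula \cite{For02,EKZ14} states that
\[
L^+_{g,n}=\int_Y\mathrm{tr}(\mathsf B\mathsf B^*).
\]
Chen, M\"oller, and Sauvaget \cite[\S1]{CMS23} proved that, for fixed $g\geq1$, the quantity $L^+_{g,n}$ is asymptotic to a constant times $n^{-1/2}$ as $n\to\infty$.

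\begin{proof}[Proof of Theorem \ref{theo:cusps}]
Let $\overline\Gamma\supseteq\Gamma$ be the stabilizer of $\overline x$. On $\overline\Gamma\backslash\Q^1$ define
\[
f:=e^{-(g+1)u_{\overline x}/2}\Big(\sum_ye^{-(g+1)u_y}\Big)^{-1/2},
\]
where $y$ runs over the primitive classes in $H_1(\overline S;\Z)$. The sum converges because $2(g+1)>2g$.

The fibers of $\overline\Gamma\backslash\Q^1\to\Mod\backslash\Q^1$ are indexed by the primitive classes, and $f^2$ sums to $1$ on each fiber. So $f$ is a unit vector when $\Mod\backslash\Q^1$ is given mass one. By Lemma \ref{lem:hodge}, $|\nabla\log f|\leq(g+1)\|\mathsf B\|$. Hence
\[
\|\nabla f\|_2^2\leq(g+1)^2L^+_{g,n}.
\]
Integrating the derivative of $f$ along the flow and averaging over directions gives $\|f\circ a_t-f\|_2^2\leq2t^2\|\nabla f\|_2^2$. Equivalently,
\[
\langle f\circ a_t,f\rangle\geq1-t^2\|\nabla f\|_2^2 .
\]

The map $\phi\mapsto\phi x-x$ is a homomorphism from $\overline\Gamma$ to the subgroup of $H_1(S;\Z)$ generated by loops around punctures, and its kernel is $\Gamma$. So $\Gamma\backslash\Q^1$ covers $\overline\Gamma\backslash\Q^1$ with a finitely generated free abelian deck group. Fix a measurable $\SO$-invariant fundamental domain for this cover. Lift $f$ to the translates of this domain indexed by a box of side $N$ in the deck group, extend by zero, and normalize to get a unit vector $f_N$.

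By dominated convergence, $\langle f_N\circ a_t,f_N\rangle\to\langle f\circ a_t,f\rangle$ as $N\to\infty$. By \eqref{eq:spherical} and \eqref{eq:decay}, it follows that
\[
\Phi_{\lambda_\Gamma}(t)\geq1-t^2\|\nabla f\|_2^2 .
\]
Letting $t\to0$ gives $\lambda_\Gamma\leq(g+1)^2L^+_{g,n}$. Finally, by Theorem \ref{theo:spec},
\[
d-\delta_{g,n}=1-\sqrt{1-4\lambda_\Gamma}\leq4\lambda_\Gamma\leq4(g+1)^2L^+_{g,n}\leq \frac{C_g}{\sqrt n}. \qedhere
\]
\end{proof}

\begin{thebibliography}{ABEM12}

\bibitem[ABEM12]{ABEM12} J. Athreya, A. Bufetov, A. Eskin, and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. \textbf{161} (2012), 1055--1111.

\bibitem[AG13]{AG13} A. Avila and S. Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. (2) \textbf{178} (2013), 385--442.

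\bibitem[AH19]{AH19} F. Arana-Herrera, \emph{Equidistribution of horospheres on moduli spaces of hyperbolic surfaces}, arXiv:1912.03856.

\bibitem[AHH]{AHH} F. Arana-Herrera and P. Honaryar, work on central limit theorems in homology for mapping classes and simple closed geodesics, arXiv preprints.

\bibitem[AR12]{AR12} A. Avila and M. J. Resende, \emph{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. \textbf{87} (2012), 589--638.

\bibitem[Bea68]{Bea68} A. F. Beardon, \emph{The exponent of convergence of Poincar\'e series}, Proc. London Math. Soc. (3) \textbf{18} (1968), 461--483.

\bibitem[Bro85]{Bro85} R. Brooks, \emph{The bottom of the spectrum of a Riemannian covering}, J. Reine Angew. Math. \textbf{357} (1985), 101--114.

\bibitem[CMS23]{CMS23} D. Chen, M. M\"oller, and A. Sauvaget, \emph{Masur--Veech volumes and intersection theory: the principal strata of quadratic differentials}, with an appendix by G. Borot, A. Giacchetto, and D. Lewa\'nski, Duke Math. J. \textbf{172} (2023); arXiv:1912.02267.

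\bibitem[DOP00]{DOP00} F. Dal'Bo, J.-P. Otal, and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. \textbf{118} (2000), 109--124.

\bibitem[EKZ14]{EKZ14} A. Eskin, M. Kontsevich, and A. Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES \textbf{120} (2014), 207--333.

\bibitem[EMM22]{EMM22} A. Eskin, M. Mirzakhani, and A. Mohammadi, \emph{Effective counting of simple closed geodesics on hyperbolic surfaces}, J. Eur. Math. Soc. \textbf{24} (2022); arXiv:1905.04435.

\bibitem[ES22]{ES22} V. Erlandsson and J. Souto, \emph{Mirzakhani's curve counting and geodesic currents}, Progress in Mathematics, vol. 345, Birkh\"auser, 2022.

\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[For02]{For02} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. (2) \textbf{155} (2002), 1--103.

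\bibitem[GM91]{GM91} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991), 209--237.

\bibitem[Iva92]{Iva92} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Translations of Mathematical Monographs, vol. 115, Amer. Math. Soc., 1992.

\bibitem[KS88]{KS88} A. Katsuda and T. Sunada, \emph{Homology and closed geodesics in a compact Riemann surface}, Amer. J. Math. \textbf{110} (1988), 145--155.

\bibitem[Mag20]{Mag20} M. Magee, \emph{Counting one-sided simple closed geodesics on Fuchsian thrice punctured projective planes}, Int. Math. Res. Not. (2020).

\bibitem[Mas82]{Mas82} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. (2) \textbf{115} (1982), 169--200.

\bibitem[Mir07]{Mir07} M. Mirzakhani, \emph{Random hyperbolic surfaces and measured laminations}, In the tradition of Ahlfors--Bers IV, Contemp. Math., vol. 432, Amer. Math. Soc., 2007, 179--198.

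\bibitem[Mir08a]{Mir08a} M. Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. (2008), Art. ID rnm116.

\bibitem[Mir08b]{Mir08b} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. (2) \textbf{168} (2008), 97--125.

\bibitem[Mir16]{Mir16} M. Mirzakhani, \emph{Counting mapping class group orbits on hyperbolic surfaces}, arXiv:1601.03342.

\bibitem[MR95]{MR95} G. McShane and I. Rivin, \emph{A norm on homology of surfaces and counting simple geodesics}, Int. Math. Res. Not. (1995), 61--69.

\bibitem[Pat26]{Pat26} I. M. Patsankov, \emph{Lengths of simple closed geodesics on hyperbolic surfaces in prescribed homology classes}, arXiv:2606.24836.

\bibitem[PS87]{PS87} R. Phillips and P. Sarnak, \emph{Geodesics in homology classes}, Duke Math. J. \textbf{55} (1987), 287--297.

\bibitem[Sul87]{Sul87} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987), 327--351.

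\bibitem[Thu98]{Thu98} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem[Tre13]{Tre13} R. Trevi\~no, \emph{On the non-uniform hyperbolicity of the Kontsevich--Zorich cocycle for quadratic differentials}, Geom. Dedicata \textbf{163} (2013), 311--338.

\bibitem[Yan19]{Yan19} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), 7259--7323.

\end{thebibliography}

\end{document}
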